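# Normal curvature in a ball: positive scalar curvature and a sharp gap theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal C(X)$ be the infimal normal curvature of immersions of a closed $n$-manifold $X$ into Euclidean unit balls. We prove that $\mathcal C(X)\le\sqrt{3n/(n+2)}$, with strict inequality if and only if $X$ admits a metric of positive scalar curvature. We also prove that if $\mathcal C(X)<\sqrt{3/2}$, then $X$ is a topological sphere or a cohomology projective plane. This constant is sharp in every dimension. It follows that the Veronese embeddings of $\mathbb{CP}^3$ and $\mathbb{HP}^3$ are optimal.

## 1. Introduction

Throughout, $X$ is a smooth, closed, connected manifold of dimension $n\ge2$. For an immersion $f:X\to\mathbb R^N$ with second fundamental form $A$, put
$$\kappa(f)=\max_{|u|=1}|A(u,u)|.$$
Let $\mathcal C(X)$ be the infimum of $\kappa(f)$ over all $N$ and all immersions into the closed unit ball of $\mathbb R^N$. Gromov asked for the value of this invariant and for its topological meaning [G1, G3]. Write
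$$\tau_n=\sqrt{3n/(n+2)}.$$

### Previous results

* Gromov proved $\mathcal C(T^n)\le\tau_n$. He deduced that $\mathcal C(X)\le\tau_m$ if $X$ immerses in $\mathbb R^m$, which gives $\tau_{2n-1}$ in general [G1, G3]. He obtained isometric versions in [G2].
* Petrunin proved $\mathcal C(T^n)=\tau_n$ [P1]. His argument shows that $\mathcal C(X)<\tau_n$ forces $X$ to admit positive scalar curvature.
* Petrunin also proved that $\mathcal C(X)<\sqrt{4/3}$ forces $X$ to be a topological sphere, and that the four projective planes attain $\sqrt{4/3}$ [P2]. He asked whether the Veronese embeddings of the higher projective spaces are optimal.
* Chodosh and Li [CL] upgraded this sphere theorem to a diffeomorphism. They showed that $\mathcal C(X)<\sqrt{3/2}$ forces $X$ to admit positive sectional curvature, and computed $\mathcal C(S^{n-1}\times S^1)=\sqrt{3/2}$.
* Chow and Wan [CW2] classified the orientable three-manifolds with $\kappa\le\sqrt{3/2}$ and proved $\mathcal C(\mathbb{RP}^3)=\sqrt{3/2}$. In [CW1] they treated $\mathbb{CP}^m$ and $\mathbb{HP}^m$ under additional assumptions on the induced metric.

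### New results

Our first theorem says that Gromov's invariant detects positive scalar curvature exactly.

**Theorem A.** *Every $X^n$ satisfies $\mathcal C(X)\le\tau_n$. The inequality is strict if and only if $X$ admits a metric of positive scalar curvature.*

This computes $\mathcal C$ for every manifold that has no such metric. Examples are all hyperbolic manifolds, the K3 surface, and the exotic spheres with nonzero $\alpha$-invariant.

Theorem A comes from a sharp isometric statement. Let $K(g,r)$ be the infimum of $\kappa(f)$ over isometric immersions of $(X,g)$ into Euclidean balls of radius $r$. Let $R_g$ be the scalar curvature.

**Theorem B.** *Let $n\ge3$. For a $C^\infty$-dense set of metrics $g$ on $X$,*
$$K(g,r)^2=\frac{3n}{n+2}\,r^{-2}-\frac{2}{n(n+2)}\min_X R_g+o(1)\qquad(r\to0).$$

Our other main result concerns the lower end of the range of $\mathcal C$.

**Theorem C.** *If $\mathcal C(X^n)<\sqrt{3/2}$, then one of the following holds:*

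1. *$X$ is homeomorphic to $S^n$;*
2. *$X=\mathbb{RP}^2$;*
3. *$n\in\{4,8,16\}$, $X$ is simply connected, and $H^*(X;\mathbb Z)\cong\mathbb Z[a]/(a^3)$.*

The example $S^{n-1}\times S^1$ shows that the constant is sharp for every $n$. Thus the optimal constant in the topological sphere theorem is $\sqrt{3/2}$ in all dimensions except $2,4,8,16$, where it is Petrunin's $\sqrt{4/3}$.

**Corollary D.**

1. *$\mathcal C(\mathbb{CP}^3)=\mathcal C(\mathbb{HP}^3)=\sqrt{3/2}$, and the Veronese embeddings attain this value.*
2. *$\sqrt{3/2}\le\mathcal C(S^p\times S^q)\le\sqrt{5/3}$ for all $p,q\ge1$.*
3. *$\mathcal C(S^p\times S^q)=\sqrt{3/2}$ if there is a bilinear map $\mathbb R^{p+1}\times\mathbb R^{q+1}\to\mathbb R^{q+1}$ with $|y\cdot x|=|y||x|$.*

Part 3 covers $S^2\times S^3$, $S^3\times S^3$ and $S^7\times S^7$. By the Hurwitz–Radon theorem, it covers infinitely many $q$ for each $p$.

We do not control the ambient dimension in Theorems A and B. We also leave open the exact value of $\mathcal C(S^2\times S^2)$, and Petrunin's question in projective dimension at least four.

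Sections 2–5 prove Theorems A and B by building immersions from approximate Laplace eigenfunctions. Sections 6–8 are independent of these. They prove Theorem C, by a Borsuk–Ulam type argument, and Corollary D.

## 2. The lower bounds in Theorems A and B

We write $\operatorname{av}$ for the average over a unit sphere, $H=\operatorname{tr}A$, and $\Delta=\operatorname{tr}\nabla^2$. Petrunin's form of the Gauss equation [P1] is
$$R=\tfrac32|H|^2-\tfrac{n(n+2)}2\operatorname{av}|A(u,u)|^2.\tag{1}$$

We first recall the known implication in Theorem A. Suppose $|f|\le1$ and $\kappa(f)<\tau_n$. Since $\kappa(f)<2$, the normal component of $f$ satisfies $|f^\perp|\ge|f|^2$ ([P1]; [CL, Lemma 12]). Hence
$$|f^\top|^2\le|f^\perp|-|f^\perp|^2\le\tfrac12(1-|f^\perp|^2).$$
Put $\psi=-\frac{3n}{4(n-1)}|f|^2$. By (1), the scalar curvature $\tilde R$ of $e^{2\psi}g$ satisfies
$$\begin{aligned}e^{2\psi}\tilde R&=R+3n(n+\langle H,f\rangle)-\tfrac{9n^2(n-2)}{4(n-1)}|f^\top|^2\\&>\tfrac32|H+nf^\perp|^2+\tfrac32n^2(1-|f^\perp|^2)-\tfrac94n^2|f^\top|^2\ge0.\end{aligned}$$
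So $X$ admits positive scalar curvature.

For Theorem B, let $f$ be isometric with $|f|\le r$, and put $w=1-|f|^2/r^2\ge0$. Then $\langle H,f\rangle=-n-\frac12r^2\Delta w$. Expanding $|H+nf/r^2|^2\ge0$ gives
$$|H|^2\ge n^2r^{-2}(1+w)+n\Delta w.$$
Fix a smooth $\chi>0$ with $\int\chi=1$. For small $r$ we have $nr^{-2}\chi+\Delta\chi\ge0$, so $\int\chi|H|^2\ge n^2r^{-2}$. By (1),
$$K(g,r)^2\ge\tau_n^2r^{-2}-\tfrac2{n(n+2)}\int\chi R.$$
Concentrating $\chi$ near a minimum of $R$ proves the lower bound in Theorem B, for every metric.

## 3. A dense class of metrics

We shall prove Theorem B for every metric with the following property.

**(G)** *For every $x\in X$ and almost every unit vector $\xi\in T_xX$, the geodesic $\gamma_\xi:\mathbb R\to X$ is injective.*

This is a variant of the non-looping condition of [SZ].

**Lemma 1.** *If $n\ge3$, the metrics satisfying (G) are $C^\infty$-dense.*

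*Proof.* Fix a metric $g$ and a separable Banach space $\mathcal V$ continuously and densely included in $C^\infty(X)$. Let $\mathcal N$ be the manifold of tuples $(x,(\xi_i,s_i,t_i)_{i=1}^4)$, where $\xi_i\in T_xX$ is $g$-unit and $s_i\ne t_i$ are real numbers. It has dimension $5n+4$.

For $\varphi\in\mathcal V$, let $\gamma_i$ be the $e^{2\varphi}g$-geodesic with initial velocity $\xi_i$. Define
$$\operatorname{ev}:\mathcal V\times\mathcal N\to(X\times X)^4,\qquad\operatorname{ev}=(\gamma_i(s_i),\gamma_i(t_i))_{i=1}^4.$$
Let $\mathcal Z$ be the set where $\operatorname{ev}$ meets the product of the four diagonals and is transverse to it. The projection $\mathcal Z\to\mathcal V$ is Fredholm of index $n+4$. By the Sard–Smale theorem, for a dense set of $\varphi$ its fibre $\mathcal Z_\varphi$ is a manifold of dimension $n+4$.

We claim that any four non-injective, geometrically distinct geodesics from $x$ come from a point of $\mathcal Z_\varphi$. If $\gamma_i$ is periodic, take $s_i=0$ and let $t_i$ be its least period. Otherwise take any self-intersection, labelled so that $|t_i|\ge|s_i|$. Let $I_i$ be the smallest interval containing $0,s_i,t_i$.

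The four arcs $\gamma_i|_{I_i}$ have finitely many intersections and self-intersections. So there is a short interval $I_i'\subset I_i$, separating $t_i$ from $0$ and $s_i$, whose image meets no other part of these arcs.

Let $Y$ be a normal Jacobi field along $\gamma_i$ with prescribed value at $t_i$. Cut it off inside $I_i'$ to obtain a field $V$ that vanishes on the side of $0$ and equals $Y$ near $t_i$. Choose $\dot\varphi\in C^\infty(X)$, supported near $\gamma_i(I_i')$ and vanishing along that arc, such that
$$|\dot\gamma_i|^2\nabla\dot\varphi=V''+\operatorname{Rm}(V,\dot\gamma_i)\dot\gamma_i$$
in the metric $e^{2\varphi}g$. This is the linearized geodesic equation. So $\dot\varphi$ moves $\gamma_i(t_i)$ by $Y(t_i)$ and fixes the other seven points. Varying $t_i$ supplies the tangential direction. Since $\mathcal V$ is dense, transversality follows. This proves the claim.

Suppose the non-injective directions at some $x$ have positive measure. Almost every quadruple of them gives distinct geodesics. The image of $\mathcal Z_\varphi$ under the projection to $(x,\xi_1,\dots,\xi_4)$ then has Hausdorff dimension at least $4(n-1)$. This is impossible, because $4(n-1)>n+4$. ∎

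## 4. Isotropic approximate eigenfunctions

Fix $g$ and let $h\to0$. An *expansion* means an asymptotic expansion in nonnegative integer powers of $h$, valid in $C^\infty(X)$. A *semiclassical differential operator* is locally a finite sum of terms $h^ka(x)(h\partial)^\alpha$ with $k\ge0$. Its principal symbol is obtained by replacing $h\partial$ by $i\xi$ and setting $h=0$.

**Lemma 2.** *There are smooth maps $F,F'$ from $X$ to a complex Hilbert space, depending on $h$, with*
$$(1+h^2\Delta)F=2ihF'\tag{2}$$
*and the following property. For semiclassical differential operators $D_1,D_2$ with principal symbols $d_1,d_2$, the Hermitian products $(D_1F,D_2F)$, $(D_1F',D_2F)$ and $(D_1F',D_2F')$ have expansions, and*
$$\begin{gathered}(D_1F,D_2F)=\operatorname{av}_{S_x^*X}(d_1\bar d_2)+O(h),\qquad(D_1F',D_2F)=O(h),\\|F'|^2=e(x)+O(h)\end{gathered}\tag{3}$$
*for a smooth function $e$. If $g$ satisfies (G) and $\varepsilon>0$, one can arrange $e\le\varepsilon$.*

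The construction combines spectral embeddings [BBG] with localization along geodesic tubes, as in [CG]. We use Egorov's theorem and the short-time parametrix for the propagator; see [Z, Chapters 10, 11, 14].

*Proof.* Let $U(t)=\exp(it(1+h^2\Delta)/2h)$. Let $\Phi_t$ be the geodesic flow on $T^*X$.

**One beam.** Take real functions $\beta\in C_c^\infty(\mathbb R)$ and $b\in C_c^\infty(\{\frac12<|\xi|<2\})$. Call $(\beta,b)$ *admissible* if every geodesic with initial covector in $\operatorname{supp}b$ is injective on $\operatorname{supp}\beta$. Quantize $b$ to an operator $B$ with a classical symbol, microsupported in $\operatorname{supp}b$, and put
$$Q_\beta=\int\beta(t)U(t)B\,dt.$$
This operator has a smooth kernel. Integration by parts gives $(1+h^2\Delta)Q_\beta=2ihQ_{\beta'}$.

For an admissible pair and $\beta_1,\beta_2\in\{\beta,\beta'\}$, we claim that
$$(2\pi h)^{n-1}\big[(D_1Q_{\beta_1})(D_2Q_{\beta_2})^*\big](x,x)$$
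has an expansion with leading term
$$\int_{S_x^*X}d_1\bar d_2\int\beta_1(s)\beta_2(s)\,b^2(\Phi_{-s}(x,\xi))\,ds\,d\xi.\tag{4}$$

The operator in brackets equals $\int U(t)C_t\,dt$, where
$$C_t=\int\beta_1(s+t)\beta_2(s)\,U(-t)D_1U(s+t)BB^*U(-s)D_2^*\,ds.$$
By Egorov's theorem, $C_t$ is a smooth family of pseudodifferential operators with classical symbols. It is microsupported at points $\Phi_s(\eta)$ with $\eta\in\operatorname{supp}b$ and $s,s+t\in\operatorname{supp}\beta$. By admissibility, $\Phi_s(\eta)$ and $\Phi_{s+t}(\eta)$ have different base points when $t\neq0$. So times $t$ bounded away from zero contribute $O(h^\infty)$ on the diagonal.

For small $t$, the parametrix writes $[U(t)C_t](x,x)$, modulo $O(h^\infty)$, as
$$(2\pi h)^{-n}\int_{T_x^*X}e^{i\phi/h}a\,d\xi,\qquad\phi=-\tfrac t2(|\xi|^2-1)+O(t^2).$$
The amplitude is classical and compactly supported away from $\xi=0$. At $t=h=0$ it equals the principal symbol of $C_0$.

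As in [Hö], apply stationary phase in the two variables $(t,|\xi|)$. The only critical point is $(0,1)$. The Hessian has determinant $-1$ and signature zero. The critical value is zero for all $x$, so the resulting expansion may be differentiated in $x$. Its leading term is (4).

**Summing beams.** Choose $\beta\in C_c^\infty(-T,T)$ with $\int\beta^2=1$. Choose finitely many smooth $\psi_l$, each supported in an interval shorter than half the injectivity radius, with $\sum\psi_l^2=1$ on $[-T,T]$.

Let $\Lambda\subset S^*X$ be the compact set of covectors whose geodesic is not injective on $[-T,T]$. Given a closed neighbourhood $V$ of $\Lambda$, choose $b_0,b_1$ with $b_0^2+b_1^2=1$ on $S^*X$, with $b_0$ supported away from $\Lambda$ and $b_1$ supported in $V$. Extend them to $T^*X$ with supports close to the original ones. Then the pairs $(\beta,b_0)$ and $(\beta\psi_l,b_1)$ are admissible.

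Let $F(x)$ be the direct sum of the corresponding kernels $Q(x,\cdot)\in L^2(X)$, multiplied by $((2\pi h)^{n-1}/|S^{n-1}|)^{1/2}$. Define $F'$ in the same way with the time cutoffs differentiated. Then (2) holds. Summing (4), and using $\int\beta^2=1$ and $\int\beta\beta'=0$, gives (3) with
$$e(x)=\int\beta'^2+\operatorname{av}_{S_x^*X}\int\beta^2\Big(\sum_l\psi_l'^2\Big)\,b_1^2\circ\Phi_{-s}\,ds.$$

Now assume (G). Choose $T$ and $\beta$ so that $\int\beta'^2<\varepsilon/2$. The second term is at most a constant, independent of $V$, times the measure of
$$S_x^*X\cap\bigcup_{|s|\le T}\Phi_s(V).$$
This measure is upper semicontinuous in $x$. By (G), it decreases to zero as $V$ shrinks to $\Lambda$. The convergence is uniform by Dini's theorem, so $e\le\varepsilon$ for small $V$. ∎

## 5. The upper bounds in Theorems A and B

We now regard Hilbert spaces as real, with $\langle\cdot,\cdot\rangle=\operatorname{Re}(\cdot,\cdot)$. For a smooth map $F$ into such a space, define
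$$J(F)=\big(|F|^2,\ h^2|dF(u)|^2,\ h^4|\nabla^2F(u,u)|^2\big).$$
This is a section of $E=\mathbb R\oplus S^2T^*X\oplus S^4T^*X$, and it is additive under direct sums. For fixed $h$, projecting $F$ to a suitable finite-dimensional subspace changes $J(F)$ arbitrarily little in any given $C^k$ norm.

For $\xi\in T_x^*X$, put $j(\xi)=(1,\xi(u)^2,\xi(u)^4)$. The map of Lemma 2 satisfies
$$J(F)=J_0+hJ_1+O(h^2),\qquad J_0=\operatorname{av}j=\Big(1,\ \frac{|u|^2}n,\ \frac{3|u|^4}{n(n+2)}\Big).$$
So $F$ is an immersion for small $h$. Its second fundamental form is the normal part of $\nabla^2F$, whence
$$\kappa(F)^2\max|F|^2\le\tau_n^2+O(h).$$
**This proves $\mathcal C(X)\le\tau_n$ for every $X$.**

For Theorem B, assume (G), fix $\varepsilon>0$, and take $F$ with $e\le\varepsilon$. We must correct $J(F)$ through order $h^2$.

Identify $E_x^*$ with the even polynomials $q$ of degree at most four on $T_x^*X$, by the rule $q[j(\xi)]=q(\xi)$. Let $E^0\subset E$ be spanned by the $j(\xi)$ with $|\xi|=1$. Its annihilator consists of the polynomials $(1-|\xi|^2)q_2$, with $q_2$ even of degree at most two.

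The map $w\mapsto\operatorname{av}(wj)$ is an isomorphism from quartic forms to $E^0$. Indeed, the dimensions agree and $w[\operatorname{av}(wj)]=\operatorname{av}w^2$. If $W$ is a semiclassical differential operator with principal symbol $w$, then (3) shows that adding $\frac12h^kWF$ to $F$, with $k\ge1$, changes $J$ by
$$h^k\operatorname{av}(wj)+O(h^{k+1}).\tag{5}$$
The same is true after other corrections of this form have been made. Thus we can add any section of $E^0$ at any positive order.

### Step 1. Removing the term of order $h$

In local coordinates put $p_{\alpha,\gamma}=\langle(h\partial)^\alpha F,(h\partial)^\gamma F\rangle$. If $|\alpha|+|\gamma|$ is odd, then $p_{\alpha,\gamma}=O(h)$ by (3), and so
$$p_{\alpha+e_i,\gamma}+p_{\alpha,\gamma+e_i}=h\partial_ip_{\alpha,\gamma}=O(h^2).$$
In pairings of even total order we may therefore move derivatives from one factor to the other, with a change of sign, modulo $O(h^2)$. Terms involving Christoffel symbols or derivatives of coefficients are also $O(h^2)$: each is either $h$ times a pairing of odd order or a multiple of $h^2$. Hence
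$$q[J(F)]=\langle q(x,-ih\partial)F,F\rangle+O(h^2).$$
For $q=(1-|\xi|^2)q_2$, this equals
$$\langle q_2(x,-ih\partial)(1+h^2\Delta)F,F\rangle+O(h^2),$$
which is $O(h^2)$ by (2) and (3). Thus $J_1\in E^0$. By (5), there is $F_1=(1+\frac12hW_1)F$ with
$$J(F_1)=J_0+h^2J_2+O(h^3).$$

### Step 2. The scalar curvature term

Put $q_*=(1-|\xi|^2)^2$. Then
$$q_*[J(F_1)]=|F_1|^2-2h^2|dF_1|^2+\tfrac13h^4\big(|\Delta F_1|^2+2|\nabla^2F_1|^2\big).$$
Let $G=\langle dF_1,dF_1\rangle$. The product rule and Bochner's formula give
$$\begin{aligned}|dF_1|^2&=-\langle\Delta F_1,F_1\rangle+\tfrac12\Delta|F_1|^2,\\|\nabla^2F_1|^2&=|\Delta F_1|^2-\langle\operatorname{Ric},G\rangle+\Delta\operatorname{tr}G-\operatorname{div}\operatorname{div}G.\end{aligned}$$
We have $|F_1|^2=1+O(h^2)$ and $h^2G=g/n+O(h^2)$ in $C^\infty$. Therefore
$$q_*[J(F_1)]=|(1+h^2\Delta)F_1|^2-\tfrac{2}{3n}h^2R+O(h^3).$$
The commutator $[h^2\Delta,W_1]$ is $h$ times a semiclassical differential operator. So (2) and (3) show that the first term on the right is $4h^2e+O(h^3)$. We conclude that
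$$q_*[J_2]=4e-\tfrac2{3n}R.$$

### Step 3. Prescribing the term of order $h^2$

Set
$$\lambda=5\varepsilon-\tfrac2{3n}R,\qquad J_*=\Big(0,0,\tfrac{3\lambda}{n(n+2)}|u|^4\Big),\qquad\Theta=J_*-J_2.$$
Then $q_*[\Theta]=5\varepsilon-4e>0$. We claim that there are finitely many smooth real functions $a_l,\phi_l$ with
$$\Theta\equiv\sum_la_l^2\,j(d\phi_l)\pmod{E^0}.\tag{6}$$

Fix $x$ and consider the convex cone generated by $E_x^0$ and all the $j(\xi)$. Its dual consists of the nonnegative polynomials $(1-|\xi|^2)q_2$. Nonnegativity forces $q_2$ to vanish on the unit sphere, so the dual is the ray through $q_*$. The interior of the cone is therefore the half-space $\{q_*>0\}$, which contains $\Theta(x)$.

It follows that, modulo $E^0_x$, the vector $\Theta(x)$ is a strictly positive combination of finitely many $j(\xi_l)$ that span $E_x/E_x^0$. Choose functions with $d\phi_l(x)=\xi_l$. Near $x$ the representation persists, with smooth positive coefficients. A partition of unity by squares gives (6).

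Now use Nash twists: put $F_2=\bigoplus_lh\,a_le^{i\phi_l/h}$. Then $J(F_2)$ is polynomial in $h$, and
$$J(F_2)=h^2\sum_la_l^2j(d\phi_l)+O(h^3).$$
Consider
$$\tilde F=\Big(1+\tfrac12\sum_{k=1}^6h^kW_k\Big)F\oplus F_2.$$
By (5) and (6), we can choose $W_2$ so that
$$J(\tilde F)=J_0+h^2J_*+O(h^3).\tag{7}$$

### Step 4. Making the map isometric

The projection $E^0\to S^2T^*X$ is onto. So we can choose $W_3,\dots,W_6$ successively to obtain
$$nh^2\langle d\tilde F,d\tilde F\rangle=(1-h^6)g+O(h^7).$$
Project to a finite-dimensional subspace, keeping this estimate and (7) valid in $C^3$. The smooth tensors
$$g_h=h^{-6}\big(g-nh^2\langle d\tilde F,d\tilde F\rangle\big)$$
then converge to $g$ in $C^3$.

By the Nash–Günther theorem [N, Gü], $g$ is induced by a free embedding, and every smooth metric $C^3$-close to $g$ is induced by a smooth map $C^2$-close to that embedding. So $g_h$ is induced by maps $\Psi_h$ that are bounded in $C^2$. The map
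$$f=\sqrt n\,h\tilde F\oplus h^3\Psi_h$$
induces exactly $g$. By (7), uniformly for unit vectors $u$,
$$|f|^2=nh^2+O(h^5),\qquad|A(u,u)|^2=\frac3{n+2}(h^{-2}+\lambda)+O(h).$$

Given small $r$, choose $h$ by $r^2=nh^2+Ch^5$, with $C$ fixed and large. Then $|f|\le r$ and
$$|A(u,u)|^2=\tau_n^2r^{-2}-\frac{2R}{n(n+2)}+\frac{15\varepsilon}{n+2}+O(r).$$
Since $\varepsilon$ is arbitrary, this completes the proof of Theorem B. ∎

To finish Theorem A, suppose $X$ admits positive scalar curvature. If $n\ge3$, Lemma 1 gives such a metric satisfying (G). Then $\mathcal C(X)\le rK(g,r)<\tau_n$ for small $r$. If $n=2$, then $X$ is $S^2$ or $\mathbb{RP}^2$, and $\mathcal C(X)\le\sqrt{4/3}<\tau_2$. ∎

## 6. The geometry below $\sqrt{3/2}$

Assume $\mathcal C(X)<\sqrt{3/2}$. By [CL, Proposition 2], $X$ admits positive sectional curvature. This proves Theorem C for $n=2$ and shows that $\pi_1X$ is finite.

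Let $n\ge3$. After scaling, we have an immersion with
$$\kappa(f)\le1,\qquad r:=\max|f|<\sqrt{3/2}.$$
Petrunin's sphere theorem rests on the absence of large equilateral triangles in the ball. Here such triangles may exist. But once two vertices are fixed, the third is confined to a Euclidean ball of radius less than one, and the preimage of such a ball has very little topology.

### The exceptional set

Let $c=f\circ\gamma$, where $\gamma$ is a unit speed geodesic. The angle between $c'(s)$ and $c'(s')$ is at most $|s-s'|$. Integrating gives
$$|c(s)-c(-s)|\ge2\sin s\qquad(0\le s\le\pi),\tag{8}$$
$$\big|\tfrac12(c(s)+c(-s))-c(0)\big|\le1\qquad(0\le s\le\pi/2).\tag{9}$$
For (8), project onto $c'(0)$. For (9), use $|c'(s)-c'(-s)|\le2\sin s$.

By (8), $r\ge1$ and geodesic loops have length at least $2\pi$. The Gauss equation gives $\sec\le1$. So the injectivity radius is at least $\pi$.

Choose $t<\pi$ close to $\pi$ and $0<\rho<1$ so that, with $L=2\sin(t/2)$,
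$$4r^2-\tfrac54L^2<\rho^2.$$
For $v$ in the unit tangent bundle $SX$, put
$$x_v=\exp(tv/2),\qquad m(v)=\tfrac12\big(f(x_v)+f(x_{-v})\big).$$
Define
$$M=SX\times X,\qquad\mathcal B=\{(v,z):|f(z)+m(v)|\le\rho\},\qquad M'=M\setminus\mathcal B.$$
The free involution $\iota(v,z)=(-v,z)$ preserves $\mathcal B$. Let $p_1,p_2:M\to X$ send $(v,z)$ to the base point of $v$ and to $z$, respectively.

We claim that
$$d(z,x_v)=d(z,x_{-v})=t\quad\Longrightarrow\quad(v,z)\in\mathcal B.\tag{10}$$
By (8), the images of the three points are at mutual distances at least $L$. Thus $|m(v)|^2\le r^2-L^2/4$ and $2\langle f(z),m(v)\rangle\le2r^2-L^2$. Adding $|f(z)|^2\le r^2$ gives (10).

Let $\Gamma\subset M$ be the set where $|f(z)+m(v)|<1$ and $z$ is a critical point of $\frac12|f+m(v)|^2$. Put $\Gamma_0=\Gamma\cap\mathcal B$.

**Lemma 3.** *The set $\Gamma$ is a submanifold with normal bundle $p_2^*TX$, and $\Gamma\to SX$ is a local diffeomorphism. There is a Thom isomorphism*
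$$H^j(M,M')\cong H^{j-n}(\Gamma,\Gamma\setminus\Gamma_0),$$
*with coefficients on the right twisted by the orientation of $p_2^*TX$. The same holds after dividing by $\iota$.*

*Proof.* The Hessian of $\frac12|f+m(v)|^2$ is at least $(1-|f+m(v)|)g$. The implicit function theorem gives the first sentence.

The negative gradient flow in $z$ preserves $\mathcal B$. Along it, the gradient decays at least as fast as $e^{-(1-\rho)s}$. So the flow deformation retracts $\mathcal B$ onto the compact set $\Gamma_0$.

Poincaré duality identifies $H_*(M,M\setminus Z)$, for compact $Z$, with the Čech cohomology of $Z$ with orientation coefficients. Hence $(M,M')\to(M,M\setminus\Gamma_0)$ is an isomorphism on homology, and so on cohomology. Excision to a tubular neighbourhood of $\Gamma$ and the relative Thom isomorphism finish the proof. All of this is $\iota$-equivariant. ∎

In particular, with any coefficients,
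$$H^j(M,M')=0=H^j(M/\iota,M'/\iota)\qquad(j<n).\tag{11}$$
In degree $n$, use $\mathbb F_2$ coefficients or assume $X$ orientable. Every class is then a linear combination of the Thom classes of the finitely many components of $\Gamma$ contained in $\Gamma_0$. These components are compact, so they are covering spaces of $SX$. The corresponding statements hold in the quotient.

### The key lemma

For $a\in H^k(X)$, write $\bar a=p_2^*a-p_1^*a$.

**Lemma 4.** *There is an open set $\Omega$ with $\Omega\cup\iota\Omega=M'$ and the following property. For $1\le k\le n-2$ and $a\in H^k(X)$, with any coefficients, $\bar a$ lifts to a class $\alpha\in H^k(M,\Omega)$. Over $\mathbb F_2$, one can arrange that $Sq^i\alpha=0$ whenever $Sq^ia=0$ and $k+i\le n-1$.*

*Proof.* The map $(p_1,p_2):M\to X\times X$ is an $S^{n-1}$-bundle. With (11), this gives
$$H^j(X\times X)\cong H^j(M)\cong H^j(M')\qquad(j\le n-2).\tag{12}$$
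Hence $M'$ is connected, and $\iota$ acts trivially on these groups.

Put $\phi_\pm=t-d(z,x_{\pm v})$ and
$$\zeta=(\phi_++\phi_-)+i(\phi_+-\phi_-).$$
By (10), $\zeta$ has no zero on $M'$. The involution replaces $\zeta$ by its complex conjugate. So the class of $\zeta/|\zeta|$ in $H^1(M';\mathbb Z)$ is anti-invariant. Since $n\ge3$, it is also invariant, by (12). This group is torsion-free, so the class vanishes. Thus $\zeta$ has a continuous argument $\theta:M'\to\mathbb R$, and $\theta+\theta\circ\iota$ is constant.

Choose $o\in X$ with $|f(o)|=r$. For $v\in S_oX$, (9) gives
$$|f(o)+m(v)|\ge2r-1\ge1.$$
So the connected invariant set $S_oX\times\{o\}$ lies in $M'$, and $\zeta=t$ on it. Normalize $\theta=0$ there. Then $\theta\circ\iota=-\theta$ everywhere.

Let $\Omega=\{\theta>-\pi/4\}$ and $O=\Omega\cap\iota\Omega=\{|\theta|<\pi/4\}$. On $O$ both $\phi_\pm$ are positive. So $z$ is joined to $x_v$ by a unique minimizing geodesic, and $p_1|_O$ is homotopic to $p_2|_O$. Fix this homotopy. It defines a difference class $\delta(a)\in H^k(M,O)$ lifting $\bar a$, and $\delta$ commutes with Steenrod squares.

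By (11) and the relative Mayer–Vietoris sequence, the sum map
$$H^j(M,\Omega)\oplus H^j(M,\iota\Omega)\to H^j(M,O)$$
is bijective for $j\le n-2$ and injective for $j=n-1$. Write $\delta(a)=\alpha_1+\alpha_2$ accordingly, and set
$$\alpha=\alpha_1+\iota^*\alpha_2.$$
Since $\iota$ acts trivially on $H^k(M)$, this class lifts $\bar a$. If $Sq^ia=0$ and $k+i\le n-1$, injectivity gives $Sq^i\alpha_1=Sq^i\alpha_2=0$. ∎

## 7. Proof of Theorem C

We have $M/\iota=PX\times X$, where $PX$ is the projectivized tangent bundle. Let $u\in H^1(PX;\mathbb F_2)$ classify the double cover $SX\to PX$. Then $H^*(M/\iota;\mathbb F_2)$ is free over $H^*(X\times X;\mathbb F_2)$ on $1,u,\dots,u^{n-1}$, with the relation
$$\sum_{i=0}^np_1^*w_i(X)\,u^{n-i}=0.\tag{13}$$

We recall Steenrod's equivariant square [Ha, §4.L; M]. For $\alpha\in H^k(M,\Omega;\mathbb F_2)$, it is a natural class in
$$H^{2k}_{\mathbb Z/2}\big(M\times M,\ (\Omega\times M)\cup(M\times\Omega);\ \mathbb F_2\big).$$
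Pulling it back by $y\mapsto(y,\iota y)$ gives
$$N\alpha\in H^{2k}(M/\iota,M'/\iota;\mathbb F_2).$$
We use three standard properties. First, $N\alpha$ pulls back to $\alpha\cup\iota^*\alpha$ on the double cover. Second, if $\alpha$ lifts $\bar a$, the definition of the Steenrod squares shows that the absolute class of $N\alpha$ is
$$\nu(a)=\sum_{i=0}^ku^{k-i}Sq^i\bar a.$$
Third, with $\operatorname{tr}$ the transfer of the double cover,
$$Sq^jN\alpha=\sum_{2i\le j}\binom{k-i}{j-2i}u^{j-2i}N(Sq^i\alpha)+\sum_{2i<j}\operatorname{tr}\big(Sq^{j-i}\alpha\cup\iota^*Sq^i\alpha\big).\tag{14}$$

### Step 1. No mod 2 cohomology below the middle dimension

Let $1\le k<n/2$ and $a\in H^k(X;\mathbb F_2)$. Lemma 4 applies, and $N\alpha=0$ by (11). The coefficient of $u^k$ in $\nu(a)=0$ gives $\bar a=0$ on $X\times X$. Hence $a=0$.

Thus $X$ is orientable, and $H_k(X;\mathbb Z)$ is finite of odd order for $1\le k<n/2$.

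### Step 2. No odd torsion

Let $\ell$ be an odd prime. We first note that
$$0\ne c\in H^j(X;\mathbb F_\ell),\quad j\text{ even},\quad0<j<n\quad\Longrightarrow\quad\bar c^{\,2}\ne0\text{ in }H^*(M).\tag{15}$$
Indeed, $H^j(X)\to H^j(SX)$ is injective, and the Künneth component of $\bar c^{\,2}$ in bidegree $(j,j)$ is $-2c\otimes c$.

Suppose $\ell$ divides the order of $H_k(X;\mathbb Z)$, with $1\le k<n/2$.

If $k$ is even, take $0\ne a\in H^k(X;\mathbb F_\ell)$. Then $\bar a^2$ lifts to $\alpha\cup\iota^*\alpha\in H^{2k}(M,M')=0$. This contradicts (15).

If $k$ is odd, let $b$ generate a cyclic summand of $H^{k+1}(X;\mathbb Z)$ of order $\ell^s>1$. Write $b=\beta a$, where $a\in H^k(X;\mathbb Z/\ell^s)$ and $\beta$ is the integral Bockstein. By Lemma 4, $\bar a$ vanishes on $\Omega$, and by invariance it vanishes on $\iota\Omega$. The same is then true of $\bar b$. Hence $\bar a\bar b$ lifts to $H^{2k+1}(M,M';\mathbb Z/\ell^s)$.

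Since $2k+1\le n$ and $X$ is orientable, Lemma 3 shows that every element of this group is the reduction of an integral class. Therefore $\bar b^2=\beta(\bar a\bar b)=0$. Reducing modulo $\ell$ contradicts (15).

Thus $H_k(X;\mathbb Z)=0$ for $1\le k<n/2$. This conclusion applies to every finite cover of $X$. If the finite group $\pi_1X$ were nontrivial, a subgroup of prime order would give a cover with $H_1\ne0$. So $X$ is simply connected.

If $n$ is odd, or if the middle homology vanishes, Poincaré duality shows that $X$ is a homotopy sphere. By the solution of the Poincaré conjecture, it is homeomorphic to $S^n$.

### Step 3. The middle dimension

It remains to treat $n=2k\ge4$, with $X$ a $(k-1)$-connected manifold and $H_k(X;\mathbb Z)$ free and nonzero. Put $w=w_k(X)$. Take any $0\ne a\in H^k(X;\mathbb F_2)$.

We have $Sq^ia=0$ for $0<i<k$. So
$$\nu(a)=u^k\bar a+\bar a^2,$$
and Lemma 4 gives a lift with $Sq^i\alpha=0$ for $0<i<k$. Formula (14) becomes
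$$Sq^kN\alpha=u^kN\alpha+\operatorname{tr}(\alpha^2\cup\iota^*\alpha).$$
The class $\alpha^2\cup\iota^*\alpha=\bar a\cup\alpha\cup\iota^*\alpha$ is the pullback of $\bar a\cup N\alpha$. Its transfer therefore vanishes modulo $2$.

By Lemma 3, $N\alpha$ is the sum of the Thom classes of certain compact components $Y_j$ of $\Gamma/\iota$. On each Thom class, $Sq^k$ acts as multiplication by $p_2^*w$. Comparing the two expressions for $Sq^kN\alpha$ under the Thom isomorphism gives
$$u^k=p_2^*w\ \text{ on each }Y_j,\qquad(u^k+p_2^*w)\,\nu(a)=0.\tag{16}$$

The space $SX$ is simply connected, so each covering $Y_j\to PX$ is either $SX\to PX$ or a diffeomorphism. In the first case $u$ vanishes on $Y_j$. But
$$u\,\nu(a)=u^{k+1}\bar a+u\bar a^2\ne0,$$
because $k+1\le n-1$. Hence some $Y_j$ is a copy of $PX$. There $u^k\ne0$, so (16) gives $w\ne0$.

By (13), $u^{2k}=p_1^*w\,u^k+p_1^*w_n(X)$. The coefficient of $u^k$ in the second equation of (16) is therefore
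$$\bar w\,\bar a+\bar a^2=0\quad\text{in }H^n(X\times X;\mathbb F_2).$$
Its component in bidegree $(k,k)$ reads $w\otimes a=a\otimes w$. Since $w\neq0$, this forces $a=w$.

Thus $H^k(X;\mathbb F_2)$ has exactly one nonzero element, and $H_k(X;\mathbb Z)=\mathbb Z$. Poincaré duality gives $H^*(X;\mathbb Z)\cong\mathbb Z[a]/(a^3)$. Adams's Hopf invariant one theorem [A] gives $k\in\{2,4,8\}$. ∎

## 8. Proof of Corollary D

All the lower bounds follow from Theorem C. The Veronese embeddings of $\mathbb{CP}^3$ and $\mathbb{HP}^3$ into the unit sphere have $\kappa=\sqrt{3/2}$ [P2]. This proves part 1.

For the other upper bounds, we use that any curve $c$ in a submanifold satisfies $|A(c',c')|\le|c''|$.

For part 2, map $S^p\times S^q$ to the unit sphere by
$$(y,x)\mapsto\tfrac1{\sqrt5}\big(\sqrt2\,y,\ \sqrt2\,x,\ y\otimes x\big).$$
Along a pair of great circles with speeds $a$ and $b$,
$$|c'|^2=\tfrac35(a^2+b^2),\qquad|c''|^2=\tfrac35(a^2+b^2)^2.$$
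So $\kappa^2\le5/3$.

For part 3, use the embedding
$$f(y,x)=\tfrac1{\sqrt3}(y,\ x,\ y\cdot x).$$
We describe it through a Clifford system, as in [FKM]. Write $L_yx=y\cdot x$ and $P_y(x_1,x_2)=(L_y^Tx_2,L_yx_1)$. Then $P_y$ is symmetric and linear in $y$, and $P_y^2=|y|^2$. The image of $f$ is
$$\big\{\big(\sqrt{1/3}\,y,\ \sqrt{2/3}\,\psi\big):\ |y|=|\psi|=1,\ P_y\psi=\psi\big\}.$$

Take unit vectors $e\perp y$ and $\eta\perp\psi$ with $P_y\eta=\eta$. The curves
$$\begin{aligned}y(s)&=\cos(2as)\,y+\sin(2as)\,e,\\\psi(s)&=(\cos as+\sin as\,P_e)(\cos bs\,\psi+\sin bs\,\eta)\end{aligned}$$
stay in this set, because $P_e$ anticommutes with $P_y$. They realize every tangent vector. The vectors $\psi,\eta,P_e\psi,P_e\eta$ are orthonormal, so at $s=0$
$$|c'|^2=\tfrac23(3a^2+b^2),\qquad|c''|^2=\tfrac{16}3a^4+\tfrac23(a^4+6a^2b^2+b^4)=\tfrac32|c'|^4.$$
Hence $\kappa(f)^2\le3/2$. ∎

## References

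[A] J. F. Adams, *On the non-existence of elements of Hopf invariant one*, Ann. of Math. 72 (1960).

[BBG] P. Bérard, G. Besson, S. Gallot, *Embedding Riemannian manifolds by their heat kernel*, Geom. Funct. Anal. 4 (1994).

[CG] Y. Canzani, J. Galkowski, *Eigenfunction concentration via geodesic beams*, J. Reine Angew. Math. 775 (2021).

[CL] O. Chodosh, C. Li, *Immersions with small normal curvature*, arXiv:2602.15728.

[CW1] T.-K. A. Chow, J. Wan, *Maximal normal curvature and Veronese rigidity*, arXiv:2607.00949.

[CW2] T.-K. A. Chow, J. Wan, *Small normal curvature and three-manifold topology*, arXiv:2608.18002.

[FKM] D. Ferus, H. Karcher, H.-F. Münzner, *Cliffordalgebren und neue isoparametrische Hyperflächen*, Math. Z. 177 (1981).

[G1] M. Gromov, *Curvature, Kolmogorov diameter, Hilbert rational designs and overtwisted immersions*, arXiv:2210.13256.

[G2] M. Gromov, *Isometric immersions with controlled curvatures*, arXiv:2212.06122.

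[G3] M. Gromov, *Lectures on immersions with controlled curvatures*, arXiv:2511.01796.

[Gü] M. Günther, *On the perturbation problem associated to isometric embeddings of Riemannian manifolds*, Ann. Global Anal. Geom. 7 (1989).

[Ha] A. Hatcher, *Algebraic Topology*, Cambridge University Press, 2002.

[Hö] L. Hörmander, *The spectral function of an elliptic operator*, Acta Math. 121 (1968).

[M] R. J. Milgram, *Unstable Homotopy from the Stable Point of View*, Lecture Notes in Math. 368, Springer, 1974.

[N] J. Nash, *The imbedding problem for Riemannian manifolds*, Ann. of Math. 63 (1956).

[P1] A. Petrunin, *Gromov's tori are optimal*, Geom. Funct. Anal. 34 (2024).

[P2] A. Petrunin, *Veronese minimizes normal curvatures*, arXiv:2408.05909.

[SZ] C. Sogge, S. Zelditch, *Riemannian manifolds with maximal eigenfunction growth*, Duke Math. J. 114 (2002).

[Z] M. Zworski, *Semiclassical Analysis*, American Mathematical Society, 2012.
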